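# Singular integrals on intrinsic Lipschitz graphs in Heisenberg groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Riesz transform is $L^2$ bounded on every intrinsic Lipschitz graph of codimension one in $\mathbb H^n$, $n\ge2$. In $\mathbb H^1$, where this is known to fail, we prove that it is bounded if and only if the vertical $\beta$-numbers of the graph satisfy a square Carleson condition. In both cases, boundedness extends to all smooth Calderón–Zygmund kernels whose vertical integral is odd.

## 1. Introduction

### 1.1 Setting

Let $\mathbb H^n=\mathbb R^{2n}\times\mathbb R$, with product
$$(x,t)(x',t')=\Big(x+x',\ t+t'+\tfrac12\sum_{i\le n}(x_ix'_{n+i}-x_{n+i}x_i')\Big),$$
and put $d=2n+1$. We use the dilations $D_r(x,t)=(rx,r^2t)$, the norm $\|(x,t)\|=(|x|^4+16t^2)^{1/4}$ and the metric $\rho(y,z)=\|y^{-1}z\|$. Let $\nabla=(X_1,\dots,X_{2n})$ be the standard left-invariant horizontal fields, $Z=\partial_t=[X_1,X_{n+1}]$, and $\Delta=\sum X_i^2$. We write $X^I$ for a product of $|I|$ of the $X_i$.

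Let $\mathbb W=\{x_1=0\}$. Up to a rotation, an *intrinsic Lipschitz graph* is a set $\Gamma=\{w\cdot\phi(w)e_1:w\in\mathbb W\}$ such that, for some $L_0<1$,
$$|x_1(p)-x_1(q)|\le L_0\,\rho(p,q)\qquad(p,q\in\Gamma).$$
Let $\chi$ be the indicator function of $\Omega=\{w\cdot se_1:s>\phi(w)\}$. Let $\mu$ be the image on $\Gamma$ of Lebesgue measure on $\mathbb W$. It is $d$-Ahlfors regular and comparable to $\mathcal H^d|_\Gamma$ [FS, CLY1].

A kernel $K$ is *bounded on $\Gamma$* if the operators
$$g\mapsto\int_{\rho(p,q)>\varepsilon}K(q^{-1}p)g(q)\,d\mu(q)$$
are bounded on $L^2(\mu)$ uniformly in $\varepsilon$. The same then holds for every $d$-regular measure on $\Gamma$. The *Riesz kernel* is $\nabla G$, where $G=c\|\cdot\|^{-2n}$ is the fundamental solution of $\Delta$.

For $p\in\Gamma$ define
$$\beta(p,r)=\inf_P\ r^{-d-1}\int_{B(p,r)}\operatorname{dist}(q,P)\,d\mu(q),$$
$$\operatorname{osc}(p,r)=r^{-d-2}\int_0^r\!\int_{B(p,r)}|\chi(z)-\chi(z\cdot(0,s^2))|\,dz\,ds.$$
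The infimum is over the vertical hyperplanes $P=\{a\cdot x+c=0\}$.

### 1.2 Previous results

- Chousionis, Fässler and Orponen [CFO1] proved that Calderón–Zygmund kernels in $\mathbb H^1$ which are uniformly bounded on vertical planes are bounded on compactly supported intrinsic $C^{1,\alpha}$ graphs. They conjectured the same for all intrinsic Lipschitz graphs.
- Chousionis, Li and Zhang [CLZ] extended that theorem to $C^{1,\alpha}$ graphs with power decay conditions at infinity, in step 2 Carnot groups.
- Fässler and Orponen [FO] proved that the Riesz kernel is bounded on $\Gamma\subset\mathbb H^1$ if $\sup_p\int_0^\infty\operatorname{osc}(p,r)\,dr/r<\infty$.
- Chousionis, Li and Young [CLY2] found an intrinsic Lipschitz graph in $\mathbb H^1$ on which the Riesz kernel is unbounded. They asked whether condition (c) below implies boundedness. They had proved in [CLY1] that (c) holds for every intrinsic Lipschitz graph when $n\ge2$.

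Boundedness on all intrinsic Lipschitz graphs for $n\ge2$ was suggested in [Or] and, to our knowledge, has remained open.

### 1.3 New results

Call $K\in C^\infty(\mathbb H^n\setminus\{0\})$ *admissible* if $|X^IK(z)|\le C_I\|z\|^{-d-|I|}$ for all $I$ and the function
$$\bar K(x)=\int_{\mathbb R}K(x,t)\,dt,\qquad x\neq0,$$
is odd. The last condition holds if $K(z^{-1})=-K(z)$. It also holds if $K(-x,t)=-K(x,t)$, as is the case for the Riesz kernel.

**Theorem 1.** *For an intrinsic Lipschitz graph $\Gamma\subset\mathbb H^n$, $n\geq1$, the following are equivalent.*

*(a) The Riesz kernel is bounded on $\Gamma$.*

*(b) Every admissible kernel is bounded on $\Gamma$.*

*(c) $\displaystyle\int_0^R\!\int_{B(p,R)}\beta(q,r)^2\,d\mu(q)\frac{dr}r\le CR^d$ for all $p\in\Gamma$ and $R>0$.*

*(d) The estimate in (c) holds with $\operatorname{osc}$ in place of $\beta$.*

*If $n\ge2$, all four statements hold for every intrinsic Lipschitz graph.*

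This answers the question of [CLY2] and proves the converse. It also replaces the Dini condition of [FO] by a necessary and sufficient condition.

**Corollary 2.** *Suppose that $n\ge2$, or that $n=1$ and (c) holds.*

*(i) Every smooth $(-d)$-homogeneous kernel which is bounded on vertical hyperplanes is bounded on $\Gamma$.*

*(ii) No closed subset of $\Gamma$ of positive $\mathcal H^d$ measure is removable for Lipschitz harmonic functions.*

*Proof.* (i) Let $P\ni0$ be a vertical hyperplane and $c_P=\int_{P\cap\{1<\|z\|<2\}}K$. On $P\cap B(0,1/2)$, the truncated operator applied to $1_{B(0,1)}$ equals $c_P\log_2(1/\varepsilon)+O(1)$. So $c_P=0$. By homogeneity, the integral of $K$ over $P\cap\{1<|x|<2\}$ vanishes too. Thus $\bar K$ integrates to zero over each equator of $S^{2n-1}$. The Funk transform is injective on even functions, so $\bar K$ is odd and (b) applies.

(ii) Suppose a nonzero measure gives mass at most $Cr^d$ to balls of radius $r$, has support of locally finite $\mathcal H^d$ measure, and has $L^2$ bounded Riesz transform. Then its support is non-removable [CFO1, CLZ]. Apply this to the restriction of $\mu$ to the given set. ∎

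Thus, for smooth homogeneous kernels, the conjecture of [CFO1] holds in $\mathbb H^n$ for $n\ge2$, and in $\mathbb H^1$ it holds exactly for the graphs satisfying (c).

Theorem 1 concerns smooth kernels. For the Hölder kernels of [CFO1] we record a much easier statement.

**Proposition 3.** *Suppose that $|K(z)|\lesssim\|z\|^{-d}$ and, for some $0<\vartheta\le1$,*
$$|K(z)-K(z')|\lesssim\rho(z,z')^\vartheta\|z\|^{-d-\vartheta}\quad\text{when }\rho(z,z')\le\|z\|/2.$$
*Suppose that the integrals of the smooth radial truncations of $K$ over vertical hyperplanes through $0$ are uniformly bounded. If $\beta(p,r)\lesssim(1+|\log r|)^{-m}$ for some $m>1+2/\vartheta$, then $K$ is bounded on $\Gamma$.*

This contains the main theorem of [CFO1]. The kernels there satisfy this cancellation condition, and the graphs satisfy $\beta(p,r)\lesssim\min(r^{\alpha/2},r^{-1})$ by [CFO1, Proposition 4.1] and compact support.

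### 1.4 Method

For (c)⇒(b), we write $K$ as an antisymmetric kernel plus a vertical derivative. The first part is treated by comparison with flat measures, following Tolsa [To]. For the second, we telescope over scales to make all errors quadratic in $\beta$.

For (a)⇒(c), we study a local version $v$ of $\Delta^{-1}Z\chi$, which is a Riesz transform of the rotated normal. Testing on the normal goes back to [FO]. We integrate by parts against $e^{\lambda v}$, and a large $\lambda$ absorbs the errors. We also use Wilson's intrinsic square function [Wi], the regularized distance of [DFM], and an integration by parts modelled on [KKPT]. A parabolic analogue of (a)⇒(c), for graphs with small constant, was recently proved by Hoffman [Ho].

The implication (b)⇒(a) is trivial. We prove (c)⇒(d) in §2 and (c)⇒(b) in §3, for all $n$. By [CLY1], this settles $n\ge2$. In §§4–5 we prove (a)⇒(c) and (d)⇒(c) for $n=1$.

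## 2. Preliminaries

Implicit constants depend on $n$, $L_0$ and the constants in the hypothesis being used. The letters $p,q$ denote points of $\Gamma$. Integrals with no measure indicated are Lebesgue integrals on $\mathbb H^n$. Put $r_k=2^{-k}$, $B_0=B(0,1)$ and $\delta(z)=\operatorname{dist}(z,\Gamma)$.

We write $f=O_k(A)$ on a set if $|X^If|\lesssim_I Ar_k^{-|I|}$ there for all $I$. Fix a smooth radial $\psi$, compactly supported in $B_0$, with $1_{B(0,1/2)}\le\psi\le1$. Let $\zeta_k=\psi\circ D_{2^k}-\psi\circ D_{2^{k+1}}$.

Every point is uniquely of the form $z=q\cdot se_1$ with $q\in\Gamma$, and
$$dz=d\mu(q)\,ds,\qquad\delta(z)\approx|s|,\qquad X_1\chi=\mu.\tag{2.1}$$
By the Lipschitz condition, $\chi$ is nondecreasing along $X_1\pm cX_i$ for a small $c>0$. Hence $X_i\chi=\nu_i\mu$ with $|\nu_i|\lesssim1$. The setting is invariant under left translations and dilations.

### 2.1 Carleson sequences

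A sequence $b=(b_k)_{k\in\mathbb Z}$ of nonnegative functions on $\Gamma$ is *Carleson* if $\sum_{j\ge k}\int_{B(p,r_k)}b_j^2\,d\mu\lesssim r_k^d$ for all $p,k$. Define
$$P_kf(p)=\int\frac{r_k\,f(q)\,d\mu(q)}{(r_k+\rho(p,q))^{d+1}},\qquad\tilde b_k^2=\sum_j2^{-|j-k|/2}b_j^2,\qquad\hat b_k^2=P_k(\tilde b_k^2).$$
We use the following immediate properties without comment:

- $b_j\le\tilde b_j\le2^{|j-k|/4}\tilde b_k$.
- The $L^2(\mu)$ average of $\tilde b_k$ over $B(p,Cr_k)$ is $\lesssim\hat b_k(p)$.
- $\hat b_j(q)\approx\hat b_k(p)$ if $|j-k|\lesssim1$ and $\rho(p,q)\lesssim r_k$.

For a function $g$, let $\omega_k(p)$ be the supremum of $|\int\theta g\,d\mu|$ over all $r_k^{-d-1}$-Lipschitz functions $\theta$ supported in $B(p,r_k)$ with $\int\theta\,d\mu=0$. If the support and the Lipschitz constant of such a $\theta$ are enlarged by bounded factors, then $|\int\theta g\,d\mu|\lesssim\tilde\omega_k(q)$ for all $q\in B(p,r_k)$. Hence
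$$\Big|\int\theta g\,d\mu\Big|\lesssim\min(\tilde\omega_k(p),\hat\omega_k(p)).\tag{2.2}$$

**Lemma 4.** *(i) If $b$ is bounded and Carleson, so is $\hat b$, and $\big\|\sum_{k\ge0}\hat b_k^2\big\|_{L^2(B(p,1),\mu)}\lesssim1$.*

*(ii) $\sum_k\|\hat\omega_k\|_{L^2(\mu)}^2\lesssim\|g\|_{L^2(\mu)}^2$. If $g$ is bounded, then $\hat\omega$ is Carleson.*

*Proof.* (i) We may take the ball to be $B_0$. Then
$$\sum_{k\ge0}\int_{B_0}\hat b_k^2\,d\mu=\sum_i2^{-|i|/2}\sum_{k\ge0}\int b_{k+i}^2\,P_k1_{B_0}\,d\mu.$$
In the inner sum, $B(0,2)$ contributes $\lesssim1+|i|$, and its complement contributes $\lesssim\sum_{k\ge0}r_k$. So $\hat b$ is Carleson.

Next use $(\sum_k\hat b_k^2)^2\le2\sum_k\hat b_k^2\sum_{j\ge k}\hat b_j^2$. On a ball of radius $r_k$, the function $\hat b_k$ is comparable to a constant and the inner sum has bounded average. This gives the $L^2$ bound.

(ii) Let $p$ run through a maximal $r_{k+1}$-separated subset of $\Gamma$, and let $\theta_{k,p}$ be nearly extremal for $\omega_k(p)$. For $j\ge k$, the $L^2(\mu)$ inner products satisfy $|\langle\theta_{k,p},\theta_{j,q}\rangle|\lesssim2^{k-j}r_k^{-d}$, and they vanish unless the supports meet. So $\sum_{j,q}r_j^d|\langle\theta_{k,p},\theta_{j,q}\rangle|\lesssim1$, and Schur's test gives
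$$\sum_{k,p}r_k^d\,\omega_k(p)^2\lesssim\|g\|_2^2.$$
Since $\omega_{k+1}\lesssim\omega_k(p)$ on $B(p,r_{k+1})$, the first claim follows for $\omega$, and then for $\hat\omega$. For bounded $g$, localization shows that $\omega$ is Carleson, and (i) applies. ∎

### 2.2 Approximating hyperplanes

Put
$$\beta_k(p)=\beta(p,r_k),\qquad\alpha=\tilde\beta,\qquad\gamma=\hat\beta.$$
These sequences are bounded. Condition (c) says that $\beta$ is Carleson.

We use affine functions $\ell(x,t)=a\cdot x+c$ with $a=(1,a')$ and $|a|\lesssim1$. Put $\chi_\ell=1_{\{\ell>0\}}$ and $\sigma_\ell=X_1\chi_\ell$. Then $Z\chi_\ell=0$ and
$$\int F(z^{-1}y)\,d\sigma_\ell(y)=\int F(-\ell(z)-a'\cdot x',x',t)\,dx'\,dt.\tag{2.3}$$
If $F=O_k(r_k^{-d})$ is supported in $B(0,Cr_k)$, this is a Lipschitz function of $(a,\ell(z)/r_k)$, with constant $\lesssim1$.

**Lemma 5.** *For all $p,k$ there is such a function $\ell=\ell_{p,k}$ for which, whenever $L\ge1$, $q\in B(p,Cr_k)$ and $j\ge k$,*
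$$\int_{B(p,Lr_k)}|\chi-\chi_\ell|\lesssim L^{1/4}(Lr_k)^{d+1}\min(\alpha_k(p),\gamma_k(p)),\tag{2.4}$$
$$|\ell(q)|\lesssim r_k\alpha_k(q),\qquad|\nabla\ell-\nabla\ell_{q,j}|\lesssim2^{(j-k)/4}\min(\alpha_k(q),\alpha_j(q)),\tag{2.5}$$
$$\int_{B(p,Cr_k)}|\ell|\,|\chi-\chi_\ell|\lesssim r_k^{d+2}\gamma_k(p)^2.\tag{2.6}$$

*Proof.* Every affine function $f$ of $x'=(x_2,\dots,x_{2n})$ satisfies
$$|f(p)|+r|\nabla f|\lesssim r^{-d}\int_{B(p,r)}|f|\,d\mu.\tag{2.7}$$
Indeed, if $p=0$, then $B(0,r)$ contains the part of the graph over $\mathbb W\cap B(0,cr)$.

Take a hyperplane attaining $\beta_k(p)$, with unit normal $a$. If $|a_1|$ is below a small constant, then (2.7) gives $\beta_k(p)\gtrsim1$, and we set $\ell=x_1-x_1(p)$. Otherwise we divide its equation by $a_1$. In both cases,
$$\int_{B(p,r_k)}|\ell_{p,k}|\,d\mu\lesssim r_k^{d+1}\beta_k(p).$$
By (2.7), if $B(p',r_{i'})\subset B(q,r_i)$ and $|i-i'|\lesssim1$, then $f=\ell_{p',i'}-\ell_{q,i}$ satisfies
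$$|f(q)|+r_i|\nabla f|\lesssim r_i\beta_i(q).\tag{2.8}$$
Compare $\ell_{p,k}$ with $\ell_{q,k-c}$ for a suitable constant $c$, and sum (2.8) along the functions $\ell_{q,i}$, $i\ge k-c$. Since $\ell_{q,i}(q)\to0$, this proves (2.5).

Summing (2.8) towards larger scales gives, for $i_0\le k$,
$$\int_{B(p,r_{i_0})}|\ell|\,d\mu\lesssim r_{i_0}^{d+1}\sum_{i=i_0}^k\beta_i(p).$$
Here $\beta_i(p)\lesssim\beta_{i-1}(q)\lesssim2^{(k-i)/4}\alpha_k(q)$ for every $q\in B(p,r_k)$.

Finally, $\chi$ and $\chi_\ell$ differ at $q\cdot se_1$ only for $s$ between $0$ and $-\ell(q)$, and there $|\ell|\le|\ell(q)|$. So (2.4) follows from (2.1) and the last display, and (2.6) follows from (2.1) and (2.5). ∎

Since $\mu-\sigma_\ell=X_1(\chi-\chi_\ell)$, every smooth $F$ supported in $B(p,Cr_k)$ satisfies
$$\Big|\int F\,d\mu-\int F\,d\sigma_{\ell_{p,k}}\Big|\lesssim r_k^{d+1}\|X_1F\|_\infty\min(\alpha_k(p),\gamma_k(p)).\tag{2.9}$$
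Also, (2.4) gives $\operatorname{osc}(p,r)\lesssim\gamma_k(p)$ for $r\approx r_k$. With Lemma 4, this proves (c)⇒(d).

## 3. Sufficiency: (c) implies (b)

### 3.1 The main estimate

**Proposition 6.** *Assume (c) and $0\in\Gamma$. For $0\le k\le N$, let $K_k=O_k(r_k^{-d})$ be supported in $B(0,r_k)$. Suppose each $K_k$ is of one of two types:*

*(A) $K_k(z^{-1})=-K_k(z)$;*

*(V) $K_k=ZH_k$, where $H_k=O_k(r_k^{2-d})$ is supported in $B(0,r_k)$.*

*Put $f_k(z)=\int K_k(z^{-1}q)\,d\mu(q)$. Then $\|\sum_kf_k\|_{L^2(B_0,\mu)}\lesssim1$, uniformly in $N$.*

*Proof.* Let $g$ be supported in $B_0$ with $\|g\|_{L^2(\mu)}=1$. Let $\omega$ be the associated sequence and $\mathcal Mg$ its Hardy–Littlewood maximal function on $\Gamma$. For a large constant $C_0$, put
$$\xi_j=\gamma_j+\hat\omega_j+r_j,\qquad\mathcal E_j=\int_{B(0,C_0)}(\xi_j^2+\gamma_j^2\,\mathcal Mg)\,d\mu.$$
By Lemma 4, $\sum_{j\ge0}\mathcal E_j\lesssim1$. It therefore suffices to prove
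$$\Big|\int gf_k\,d\mu\Big|\lesssim\sum_{j\ge0}2^{-|j-k|/2}\mathcal E_j.\tag{3.1}$$

For $\delta(z)<50r_j$, let $S_jg(z)$ be the $\mu$-average of $g$ with weight $q\mapsto\psi(D_{2^j/200}(z^{-1}q))$. Put $\varphi_0=S_0g$ and $\varphi_j=S_jg-S_{j-1}g$ for $j\ge1$. On $B(p,20r_j)$ we have
$$S_jg=O_j\Big(\inf_{B(p,r_j)}\mathcal Mg\Big),\qquad S_jg-S_jg(p)=O_j(\xi_j(p)),\qquad\varphi_j=O_j(\xi_j(p)).\tag{3.2}$$
The last two bounds follow from (2.2), because differences and derivatives of the normalized weights have mean zero. For $\varphi_0$, use $\xi_0\ge1$ instead. Likewise, $|\varphi_j|\lesssim\tilde\omega_j$ on $\Gamma$ for $j\ge1$.

Let $\mathcal N_j$ be a maximal $r_j$-separated subset of $\Gamma$. For $p\in\mathcal N_j$, choose $\theta_{j,p}=O_j(1)$ supported in $B(p,8r_j)$, so that $\sum_p\theta_{j,p}=1$ on $\{\delta\le4r_j\}$. Only points $p\in B(0,C_0/2)$ contribute below. Summing over those points,
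$$\sum_pr_j^d\Big(\xi_j(p)^2+\gamma_j(p)^2\inf_{B(p,r_j)}\mathcal Mg\Big)\lesssim\mathcal E_j.$$

A superscript $\ell$ means that $\mu,\chi$ are replaced by $\sigma_\ell,\chi_\ell$ in a definition. By (2.3), $f_k^\ell$ is a Lipschitz function of $\ell/r_k$. It vanishes on $\{\ell=0\}$ in case (A), and everywhere in case (V). By (2.9), for $\ell=\ell_{p,k}$,
$$f_k-f_k^\ell=O_k\big(\min(\alpha_k(p),\gamma_k(p))\big)\quad\text{on }B(p,Cr_k).\tag{3.3}$$

**Step 1: replacing $g$ by $S_kg$.** By (3.3) and (2.5), $|f_k|\lesssim\alpha_k$ on $\Gamma$. Let $j\ge k$ and $\rho(q,q')\lesssim r_j$. Comparing $\ell=\ell_{q,k}$ with $\ell_{q,j}$, we get from (2.5)
$$|\ell(q)-\ell(q')|\lesssim r_j2^{(j-k)/4}(\alpha_j(q)+\alpha_j(q')).$$
With (3.3), this yields
$$|f_k(q)-f_k(q')|\lesssim2^{-3(j-k)/4}(\alpha_j(q)+\alpha_j(q')).$$
Put $F_k=S_kf_k$ and $F_j=S_jf_k-S_{j-1}f_k$ for $j>k$. Then $f_k=\sum_{j\ge k}F_j$ uniformly on $\Gamma$, and $F_j=O_j(2^{-3(j-k)/4}\gamma_j(p))$ on $B(p,20r_j)$.

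If $\theta=O_j(1)$ is supported in $B(p,8r_j)$, then
$$\Big|\int\theta\,(g-S_kg)\,d\mu\Big|\lesssim2^{(j-k)/4}r_j^d\,\xi_j(p).$$
To see this, write
$$g-S_kg=(g-S_jg(p))+(S_jg(p)-S_jg)+\sum_{k<i\le j}\varphi_i.$$
Use (2.2) for the first term, (3.2) for the second, and $|\varphi_i|\lesssim2^{(j-i)/4}\tilde\omega_j$ for the third. Applying this to $\theta_{j,p}F_j$ and summing gives
$$\Big|\int(g-S_kg)f_k\,d\mu\Big|\lesssim\sum_{j\ge k}2^{-(j-k)/2}\mathcal E_j.$$
It remains to estimate $\int S_kg\,f_k\,d\mu$.

**Step 2: type (A).** On $\Gamma$ we have $S_kg=\sum_{j=0}^k\sum_p\theta_{j,p}\varphi_j$. By (3.2), it suffices to show that
$$\Big|\int\theta f_k\,d\mu\Big|\lesssim2^{-3(k-j)/4}r_j^d\,\gamma_j(p)\tag{3.4}$$
whenever $j\le k$ and $\theta=O_j(1)$ is supported in $B(p,8r_j)$.

Put $\Phi(z,y)=\frac12(\theta(z)-\theta(zy))K_k(y)$. Then
$$\Phi(z,\cdot)=O_k(2^{j-k}r_k^{-d}),\qquad|\nabla_z\Phi|\lesssim2^{j-k}r_k^{-d}r_j^{-1}.$$
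By antisymmetry,
$$\int\theta f_k\,d\mu=\iint\Phi(q,q^{-1}q')\,d\mu(q')\,d\mu(q).\tag{3.5}$$
Let $\ell=\ell_{p,j}$, $a=\nabla\ell$ and $J(z)=\int\Phi(z,y)\,d\sigma_{a\cdot x}(y)$. In the inner integral of (3.5), use (2.9) to replace $\mu$ by $\sigma_{\ell_{q,k}}$. Then use (2.3) and (2.5) to change the parameters $(\nabla\ell_{q,k},\ell_{q,k}(q)/r_k)$ to $(a,0)$. This gives
$$\Big|\int\Phi(q,q^{-1}q')\,d\mu(q')-J(q)\Big|\lesssim2^{j-k}\,2^{(k-j)/4}\alpha_j(q).$$
Both terms on the left vanish outside $B(p,9r_j)$. Since $|\nabla J|\lesssim2^{j-k}/r_j$, (2.9) also gives
$$\Big|\int J\,d\mu-\int J\,d\sigma_\ell\Big|\lesssim2^{j-k}r_j^d\,\gamma_j(p).$$
Finally, (3.5) holds for $\sigma_\ell$ as well, so $\int J\,d\sigma_\ell=\int\theta f_k^\ell\,d\sigma_\ell=0$. This proves (3.4).

**Step 3: type (V).** The function $f_k$ is supported in $\{\delta\le r_k\}$. By (2.1),
$$\int S_kg\,f_k\,d\mu=-\int\chi f_k\,X_1S_kg-\int\chi\,S_kg\,X_1f_k.\tag{3.6}$$
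The first term is $O(\mathcal E_k)$ by (3.2) and (3.3).

Let $\tilde X_1$ be the right-invariant field corresponding to $X_1$, and put $\Psi_k=-r_k^{-1}\tilde X_1X_1H_k$. This function is $O_k(r_k^{-d-1})$ and has integral zero. For $0\le i\le k$, define
$$\Psi_i=(r_k/r_i)^{d+1}\Psi_k\circ D_{r_k/r_i},\qquad U_i(z)=\int\Psi_i(z^{-1}y)\chi(y)\,dy,\qquad I_i=\int\chi\,S_ig\,ZU_i.$$
Each $U_i$ is $O_i(1)$ and is supported in $\{\delta\le r_i\}$. We have $X_1f_k=r_kZU_k$, so the second term in (3.6) is $-r_kI_k$.

Clearly $|I_0|\lesssim1\lesssim\mathcal E_0$. For $i\ge1$, put $W_i=U_i-U_{i-1}$. Then
$$I_i-I_{i-1}=\int\chi\,\varphi_i\,ZU_i+\int\chi\,Z(W_i\,S_{i-1}g)-\sum_{j<i}\int\chi\,W_i\,Z\varphi_j.\tag{3.7}$$
By dilation, $U_i^\ell$ is a Lipschitz function of $\ell/r_i$, and this function is the same for all $i$. Hence
$$ZU_i^\ell=0,\qquad|W_i^\ell|\lesssim|\ell|/r_i.$$
For $\ell=\ell_{p,i}$, (2.4) shows that $U_i-U_i^\ell$ and $W_i-W_i^\ell$ are $O_i(\gamma_i(p))$ on $B(p,8r_i)$. In particular $|ZU_i|\lesssim r_i^{-2}\gamma_i(p)$ there, so the first term in (3.7) is $O(\mathcal E_i/r_i)$.

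For the second term, put $F=\theta_{i,p}W_iS_{i-1}g$ and $\ell=\ell_{p,i}$. We have
$$|ZF|\lesssim r_i^{-2}\big(\gamma_i(p)+|\ell|/r_i\big)\inf_{B(p,r_i)}\mathcal Mg.$$
By (2.4) and (2.6),
$$\Big|\int\chi\,ZF\Big|=\Big|\int(\chi-\chi_\ell)ZF\Big|\lesssim r_i^{d-1}\gamma_i(p)^2\inf_{B(p,r_i)}\mathcal Mg.$$
Summing over $p$, the second term is also $O(\mathcal E_i/r_i)$.

For the third term, take $j<i$, $p\in\mathcal N_j$ and $\ell=\ell_{p,j}$. The function $\chi_\ell W_i^\ell$ does not depend on $t$. By Young's inequality and (2.4),
$$\begin{aligned}\Big|\int\chi W_i\,Z(\theta_{j,p}\varphi_j)\Big|&\lesssim r_j^{-2}\xi_j(p)\int_{B(p,8r_j)}|\chi W_i-\chi_\ell W_i^\ell|\\&\lesssim r_j^{-2}\xi_j(p)\int_{B(p,10r_j)}|\chi-\chi_\ell|\ \lesssim\ r_j^{d-1}\xi_j(p)^2.\end{aligned}$$
So the $j$-th summand in (3.7) is $O(\mathcal E_j/r_j)$. Summing (3.7) over $i$ gives
$$r_k|I_k|\lesssim\sum_{j\le k}(1+k-j)2^{j-k}\mathcal E_j.$$
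This completes the proof of (3.1). ∎

### 3.2 Proof of (c)⇒(b)

Let $K$ be admissible. Write $K=K^a+K^s$, with parts odd and even under $z\mapsto z^{-1}=-z$. All vertical integrals of $K^s$ vanish, so we can set
$$H(x,t)=\int_{-\infty}^tK^s(x,t')\,dt'=-\int_t^\infty K^s(x,t')\,dt'.$$
Using the first formula for $t\le0$ and the second for $t\ge0$, we see that $H$ is smooth away from $0$ and $|X^IH(z)|\lesssim\|z\|^{2-d-|I|}$. Thus $K=\sum_kK_k$, where
$$K_k=\zeta_kK^a+Z(\zeta_kH).$$
Both $K_k(z)$ and $K_k(z^{-1})$ are sums of kernels of types (A) and (V).

Let $T_kg(p)=\int K_k(p^{-1}q)g(q)\,d\mu(q)$ and $T=\sum_{k=k_0}^{k_1}T_k$. The kernel of $T$ satisfies the standard size and Hölder estimates uniformly in $k_0,k_1$. By the $T1$ theorem on spaces of homogeneous type [DJS], $T$ is bounded on $L^2(\mu)$ provided that $T1,T^*1\in BMO$ and $T$ is weakly bounded.

Let $B$ be a ball of radius $r_j$ centred on $\Gamma$. The function $\sum_{k<j}T_k1$ has bounded oscillation on $B$. By Proposition 6, rescaled, $\sum_{k\ge j}T_k1$ has bounded $L^2$ average on $B$. So $T1\in BMO$, and likewise $T^*1\in BMO$. If $\theta$ is a normalized Hölder bump on $B$, then $T\theta-\theta\sum_{k\ge j}T_k1$ is bounded, by summing two geometric series. This gives weak boundedness.

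All these bounds are uniform in $k_0,k_1$. The operator $T^*$ differs from the corresponding sharp double truncation of $K$ by $O(\mathcal Mg)$. Letting $k_0\to-\infty$ proves (b). ∎

### 3.3 Proof of Proposition 3

Now take $K_k=\zeta_kK$. The functions $r_k^dK_k\circ D_{r_k}$ are uniformly $\vartheta/2$-Hölder in the Euclidean metric. Mollifying them at scale $\tau\le1$ gives an error $O(\tau^{\vartheta/2})$ and a gradient $O(\tau^{\vartheta/2-1})$. Applying (2.9) and (2.3) and optimizing $\tau$, we obtain
$$\Big|T_k1(p)-\int K_k\,d\sigma_{a\cdot x}\Big|\lesssim\big(\alpha_k(p)+|a-\nabla\ell_{p,k}|\big)^{\vartheta/2}.$$
By (2.8), the limits $a_\pm=\lim_{k\to\pm\infty}\nabla\ell_{p,k}$ exist. Take $a=a_+$ for $k\ge0$ and $a=a_-$ for $k<0$. The right side is then $\lesssim(1+|k|)^{-(m-1)\vartheta/2}$, which is summable.

By the cancellation hypothesis, all the sums $\sum_{k=k_0}^{k_1}T_k1$ are therefore uniformly bounded. The same holds for the adjoints. We conclude as in §3.2. ∎

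## 4. Two local estimates in $\mathbb H^1$

From now on $n=1$, so $d=3$. Write $X=X_1$, $Y=X_2$ and $Y\chi=\nu\mu$. Let $\omega$ be the sequence associated with the bounded function $g=\nu$. By Lemma 4, $\hat\omega$ is Carleson.

Fix a large constant $\Lambda$, depending only on $L_0$, and define
$$o_k(p)=\sup_\theta\ r_k^{-2}\Big|\int\chi\,Z\theta\Big|.$$
The supremum is over $\theta\in C_c^\infty(B(p,\Lambda r_k))$ with $|X^I\theta|\le r_k^{-|I|}$ for $|I|\le2$. Subtracting from $\chi$ its averages over vertical segments shows, as in [FO], that $o_k(p)\lesssim\operatorname{osc}(p,Cr_k)$. So (d) implies that $o$ is Carleson.

### 4.1 Vertical regularity controls flatness

**Lemma 7.** *For every $\varepsilon>0$ we have $\beta_k\le\varepsilon\gamma_k+C_\varepsilon(\hat\omega_k+o_k)$.*

*Proof.* Take $k=0$ and $p=0$, and put $\kappa=\hat\omega_0(0)+o_0(0)$. Let $\bar\nu$ be the average of $\nu$ with respect to $\psi\mu$. Put $Y'=Y-\bar\nu X$ and $\ell_0=x_1+\bar\nu x_2$, so that $Y'\ell_0=0$. We have $Y'\chi=(\nu-\bar\nu)\mu$. By (2.2), every $\theta\in C_c^\infty(B(0,\Lambda))$ therefore satisfies
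$$\Big|\int\chi\,Y'\theta\Big|+\Big|\int\chi\,Z\theta\Big|\lesssim\kappa\|\theta\|_{C^2}.$$

Let $\tau=r_j$ be small, and let $\psi_\tau$ be the multiple of $\psi\circ D_{1/\tau}$ with integral $1$. Put $f(z)=\int\psi_\tau(z^{-1}y)\chi(y)\,dy$. A left-invariant derivative in $z$ acts on $\psi_\tau$ as minus the corresponding right-invariant derivative. The right- and left-invariant horizontal derivatives of $\psi_\tau$ differ by $Z(l\psi_\tau)$, with $l$ linear in $x$. Hence, on $B(0,\Lambda-1)$,
$$|Y'f|+|Zf|\le C_\tau\kappa,\qquad\Big|Xf(z)-\int\psi_\tau(z^{-1}q)\,d\mu(q)\Big|\le C_\tau\kappa.\tag{4.1}$$
The last integral is nonnegative, and it is $\gtrsim1/\tau$ when $\delta(z)\le\tau/4$. We may assume that $C_\tau\kappa$ is small, since $\beta\lesssim1$.

Let $q,q'\in\Gamma\cap B_0$ and $s=\ell_0(q')-\ell_0(q)$. The points $q\cdot se_1$ and $q'$ lie in the same level set of $\ell_0$. They are joined by a $Y'$-segment and a $Z$-segment inside $B(0,\Lambda-1)$, so
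$$|f(q\cdot se_1)-f(q')|\le C_\tau\kappa.$$
By (2.1), $c\le f(q')\le1-c$. On the other hand, $f\in\{0,1\}$ where $\delta>\tau$. Hence $|s|\lesssim\tau$. Integrating the estimate for $Xf$ in (4.1) from $q$ to $q\cdot se_1$ now gives
$$|s|\lesssim\tau|f(q)-f(q')|+C_\tau\kappa.$$

A half-space whose boundary contains $0$ has $\psi_\tau$-mass $1/2$. So (2.4) and (2.5) give $|f(q)-\frac12|\lesssim\alpha_j(q)\le\tau^{-1/4}\alpha_0(q)$, and similarly for $q'$. Therefore
$$|\ell_0(q)-\ell_0(q')|\lesssim\tau^{3/4}(\alpha_0(q)+\alpha_0(q'))+C_\tau\kappa.$$
Averaging over $q,q'$ gives $\beta_0(0)\lesssim\tau^{3/4}\gamma_0(0)+C_\tau\kappa$. Choose $\tau$ small. ∎

### 4.2 A potential that controls vertical regularity

Define
$$v_j(z)=-\int Z(\zeta_jG)(z^{-1}y)\chi(y)\,dy,\qquad V_k=\sum_{0\le j\le k}v_j,\qquad v=\sum_{j\ge0}v_j.$$
The $v_j$ are uniformly bounded and supported in $\{\delta\le r_j\}$. So the series converges in $L^1_{loc}$ and is locally finite off $\Gamma$. We have $v=(Z\chi)*(\psi G)$, and $\Delta(\psi G)$ is the Dirac mass plus a test function. Hence, in the sense of distributions,
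$$\Delta v=Z\chi+\mathfrak e,\qquad\|\mathfrak e\|_\infty\lesssim1.\tag{4.2}$$
Since $Z=XY-YX$, we also have
$$v_j(z)=\int\big[Y(\zeta_jG)(z^{-1}q)-\nu(q)\,X(\zeta_jG)(z^{-1}q)\big]\,d\mu(q).\tag{4.3}$$

In the definition of $v_j$ we may replace $\chi$ by $\chi-\chi_{\ell_{q,k}}$. Thus (2.4) gives $v_j=O_j(2^{(k-j)/4}\gamma_k(q))$ on $B(q,mr_k)$ for $j\le k+m$, with constants depending on $m$. Summing in $j$ yields
$$|V_j(z)-V_k(q)|\lesssim_m\gamma_k(q)\qquad\text{if }|j-k|\le m,\ z\in B(q,mr_k).\tag{4.4}$$
Likewise, for $z=q\cdot se_1$ with $r_{k+1}<|s|\le r_k$,
$$|v(z)-V_k(q)|+|s|\,|\nabla v(z)|+s^2|Zv(z)|\lesssim\gamma_k(q).\tag{4.5}$$
In particular, the following sequence is bounded:
$$u_k(q)=\Big(\int_{r_{k+1}<|s|\le r_k}|\nabla v(q\cdot se_1)|^2\,|s|\,ds\Big)^{1/2}.$$

**Lemma 8.** *For $k\ge0$ we have $o_k\lesssim\hat u_k+\gamma_k^2+r_k$.*

*Proof.* Put $r=r_k$ and $B=B(p,\Lambda r)$. We first show that $v$ is nearly constant on each side of $\Gamma$.

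Let $L$ be a large constant. Integrating along $X$-lines and using (2.1),
$$\int_{B\cap\Omega}|v(z)-v(z\cdot Lre_1)|\,dz\lesssim\int_{B(p,Cr)}\delta\,|\nabla v|.$$
The set $B\cdot Lre_1$ lies in a ball of radius $O(\sqrt L\,r)$ about $p\cdot Lre_1$, whereas $\delta(p\cdot Lre_1)\approx Lr$. For large $L$, Jerison's Poincaré inequality [Je] on that ball bounds the $L^1$ distance from $v$ to its mean $c_+$ by the same right side.

Argue in the same way on the other side of $\Gamma$, obtaining $c_-$, and put $J=c_+-c_-$. By Cauchy–Schwarz in $s$,
$$\int_B|v-c_--J\chi|\lesssim\int_{B(p,Cr)}\delta|\nabla v|\lesssim\sum_{j\ge k-C}r_j\int_{B(p,C'r)}u_j\,d\mu\lesssim r^4\hat u_k(p).$$
By (4.2), each $\theta$ in the definition of $o_k(p)$ thus satisfies
$$\Big|\int\chi\,Z\theta+J\int\chi\,\Delta\theta\Big|\lesssim r^2(\hat u_k(p)+r).\tag{4.6}$$

It remains to bound the jump $J$. Since $o_k\lesssim1$, we may assume that $\gamma_k(p)$ is small. Let $\ell=\ell_{p,k}$ and $\theta_0(z)=\psi(D_{1/(\Lambda r)}(p^{-1}z))$, and test (4.6) with $\theta=\theta_0\ell/r$. By (2.6),
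$$\Big|\int\chi\,Z\theta\Big|=r^{-1}\Big|\int(\chi-\chi_\ell)\,\ell\,Z\theta_0\Big|\lesssim r^2\gamma_k(p)^2.$$
By (2.4),
$$\int\chi\,\Delta\theta=-r^{-1}|\nabla\ell|^2\int\theta_0\,d\sigma_\ell+O(r^2\gamma_k(p)).$$
This has absolute value $\gtrsim r^2$, because $|\ell(p)|\lesssim r$ and $\Lambda$ is large. Hence $|J|\lesssim\hat u_k(p)+\gamma_k(p)^2+r$. Insert this bound in (4.6) for general $\theta$. ∎

## 5. Necessity: (a) or (d) implies (c)

We use the weak geometric lemma [CFO2]: for every intrinsic Lipschitz graph in $\mathbb H^1$ and every $\eta'>0$, the sequence $b_k=1_{\{\beta_k>\eta'\}}$ is Carleson. It is proved there for the larger, $L^\infty$-based $\beta$-numbers. Since $\gamma\lesssim\eta'+\hat b$, Lemma 4 shows that
$$1_{\{\gamma_k>\eta\}}\text{ is Carleson for every }\eta>0,\tag{5.1}$$
with a constant depending on $\eta$.

### 5.1 A weighted norm

Normalize an arbitrary ball of dyadic radius centred on $\Gamma$ to be $B_0$.

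Suppose first that (a) holds. By (4.3), on $\Gamma\cap B_0$ each $V_k$ differs by $O(1)$ from a combination of truncated adjoint Riesz transforms of $1_{B(0,2)}$ and $\nu1_{B(0,2)}$. By Cotlar's inequality [NTV], the maximal truncations of an $L^2$ bounded Calderón–Zygmund operator are $L^2$ bounded. So there is a set $E\subset\Gamma\cap B_0$ with
$$\mu(E)\ge\tfrac12\mu(B_0),\qquad\sup_k|V_k|\lesssim1\ \text{ on }E.$$
In this case $\lambda\ge1$ is a parameter to be chosen. If instead (d) holds, take $E=\Gamma\cap B_0$ and $\lambda=0$.

Let $\eta>0$ and $N\in\mathbb N$. For $0\le k\le N$, put
$$E_k=\{q\in\Gamma:\operatorname{dist}(q,E)\le r_k,\ \gamma_k(q)\le\eta\},$$
and put $E_k=\emptyset$ for all other $k$. Define
$$w_k=e^{\lambda V_k}1_{E_k},\qquad\|b\|_w^2=\sum_k\int b_k^2\,w_k\,d\mu.$$
By (4.4), $|\lambda V_k|\le M:=C\lambda$ on $E_k$.

From now on, $C$ and the implicit constants are independent of $\lambda,\eta,N$. The constant $C_*$ may depend on all parameters except $N$ and the original ball.

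**Lemma 9.** *If $\eta$ is small enough in terms of $\lambda$, then $\|\hat b\|_w\le C\|b\|_w+C_*$ for every sequence with $0\le b_k\lesssim1$.*

*Proof.* We have $\|\hat b\|_w^2=\sum_j\int b_j^2w_j^*\,d\mu$, where $w_j^*=\sum_k2^{-|j-k|/2}P_kw_k$.

Let $q\in E_j$. The pairs $(k,p)$ with $|k-j|>m$ or $\rho(p,q)>mr_k$ contribute at most $Ce^M/m$ to $w_j^*(q)$. Fix $m$ so large that this is at most $e^{-M}\le w_j(q)$. For the remaining pairs, (4.4) gives $\lambda|V_k(p)-V_j(q)|\le C_m\lambda\eta\le1$ if $\eta$ is small. Thus $w_j^*\le Cw_j$ on $E_j$.

It remains to show that $\sum_j\int_{\Gamma\setminus E_j}w_j^*\,d\mu\le C_*$. For this it suffices to prove, for each $i\in\mathbb Z$,
$$\sum_{k=0}^N\int_{\Gamma\setminus E_{k+i}}P_k1_{E_k}\,d\mu\le C_*(1+|i|).$$
The complement of $B(0,4)$ contributes $\lesssim\sum_kr_k$. A point $q\in B(0,4)$ can lie outside $E_{k+i}$ for three reasons.

- We may have $k+i\notin[0,N]$. This happens for at most $|i|$ values of $k$.
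- We may have $k+i\in[0,N]$ and $\gamma_{k+i}(q)>\eta$. These terms contribute at most $C_*$, by (5.1).
- We may have $R:=\operatorname{dist}(q,E)>r_{k+i}$. Then $P_k1_{E_k}(q)\lesssim\min(1,r_k/R)$, and the sum over such $k$ is $\lesssim1+|i|$. ∎

The next lemma supplies the small factor needed for absorption.

**Lemma 10.** *Assume (a). If $\eta$ is small enough in terms of $\lambda$, then*
$$\|u\|_w^2\le C\lambda^{-1}\|\gamma\|_w^2+C_*.$$

*Proof.* Write each $z\notin\Gamma$ as $q\cdot se_1$ with $r_{k+1}<|s|\le r_k$, and put $\gamma(z)=\gamma_k(q)$. Let $\mathcal W$ be the set of such $z$ for which $q\in E_k$.

*A cutoff.* Take a Whitney partition of unity on $\mathbb H^1\setminus\Gamma$, and let $\Theta$ be the sum of the members whose supports meet $\mathcal W$. Then $\Theta$ has compact support off $\Gamma$, and $\delta|\nabla\Theta|+\delta^2|Z\Theta|\lesssim1$. On $\mathcal W$ we have $\Theta=1$, and $\nabla\Theta$ and $Z\Theta$ vanish. On the support of $\Theta$,
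$$\gamma(z)\lesssim\eta,\qquad\max(\operatorname{dist}(q,E),r_N)\lesssim|s|\lesssim1.$$
In particular $|v|\lesssim1$ there, by (4.4) and (4.5).

A point of this support outside $\mathcal W$ satisfies $\gamma(z)>\eta$, or $|s|\approx1$, or $|s|\approx\max(\operatorname{dist}(q,E),r_N)$. So (2.1) and (5.1) give
$$\int_{\operatorname{supp}\Theta\setminus\mathcal W}\frac{dz}{\delta(z)}\le C_*.\tag{5.2}$$

*A regularized distance.* Put
$$h(z)=\Big(\int\|z^{-1}q'\|^{-4}\,d\mu(q')\Big)^{-1}\approx\delta(z).$$
Let $z\in\operatorname{supp}\Theta$ and $\ell=\ell_{q,k}$. Then $\chi=\chi_\ell$ on $B(z,\delta(z)/2)$. Indeed, otherwise they would differ on a fixed proportion of $B(z,\delta(z))$, contradicting (2.4) for small $\eta$. In particular $|\ell(z)|\approx\delta(z)$.

By (2.3) and scaling, $h^\ell=c_\ell|\ell|$ with $c_\ell\approx1$. Use $\mu-\sigma_\ell=X(\chi-\chi_\ell)$ and apply (2.4) on dyadic annuli. This gives $1/h-1/h^\ell=O_k(\gamma_k(q)/r_k)$ near $z$. Hence $h=c_\ell|\ell|+O_k(r_k\gamma_k(q))$ near $z$. On $\operatorname{supp}\Theta$ we therefore have
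$$\operatorname{sgn}(s)\,Xh\approx1,\qquad|Yh|\lesssim1,\qquad|X^Ih|\lesssim\gamma\,\delta^{1-|I|}\quad(|I|=2,3).\tag{5.3}$$

*A divergence identity.* Put $F=e^{\lambda v}$ and
$$\mathsf a=\frac{Xh}{|\nabla h|^2},\qquad\mathsf b=\frac{Yh}{|\nabla h|^2},\qquad\mathsf c=\frac{\mathsf b}{2Xh}.$$
Define
$$A_1=\mathsf ah\,XF-\mathsf bh\,YF+\mathsf ch^2ZF-F,\qquad A_2=\mathsf ah\,YF+\mathsf bh\,XF,\qquad A_3=-\mathsf ch^2XF.$$
Since $[X,Y]=Z$ and $[X,Z]=0$,
$$\begin{aligned}XA_1+YA_2+ZA_3={}&\mathsf ah\,\Delta F+(\mathsf aXh+\mathsf bYh-1)XF+(\mathsf aYh-\mathsf bXh)YF\\&+(2\mathsf cXh-\mathsf b)\,h\,ZF+\mathrm{Err}.\end{aligned}$$
The three coefficients in parentheses vanish. The term $\mathrm{Err}$ collects the terms containing $Zh$ or a derivative of $\mathsf a,\mathsf b,\mathsf c$. By (5.3) and (4.5),
$$|\mathrm{Err}|\lesssim\gamma\,(|\nabla F|+\delta|ZF|)\lesssim\lambda F\gamma^2/\delta.$$
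Also, $|A_1|+|A_2|+|A_3|/\delta\le C_*$ on $\operatorname{supp}\Theta$. By (4.2), $\Delta F=F(\lambda^2|\nabla v|^2+\lambda\mathfrak e)$ off $\Gamma$.

Multiply the identity by the smooth function $\operatorname{sgn}(s)\Theta$ and integrate. After integration by parts, (5.2) bounds the left side by $C_*$. The contribution of $\mathfrak e$ is at most $C_*$, and so is that of $\mathrm{Err}$ outside $\mathcal W$. Since $\operatorname{sgn}(s)\,\mathsf ah\approx\delta$, we obtain
$$\lambda^2\int_{\mathcal W}F|\nabla v|^2\delta\le C\lambda\int_{\mathcal W}F\,\frac{\gamma^2}\delta+C_*.$$
If $\lambda\eta\le1$, then (4.5) gives $F(z)\approx w_k(q)$ on $\mathcal W$. By (2.1), the two integrals are comparable to $\|u\|_w^2$ and $\|\gamma\|_w^2$ respectively. ∎

### 5.2 End of the proof of Theorem 1

Since $\hat\omega$ is Carleson, Lemmas 9 and 7 give
$$\|\gamma\|_w\le C\|\beta\|_w+C_*\le C\varepsilon\|\gamma\|_w+C_\varepsilon\|o\|_w+C_*.$$
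All these norms are finite because $N$ is finite. Fix $\varepsilon$, independently of $\lambda$ and $\eta$, so that $C\varepsilon\le1/2$. Then
$$\|\gamma\|_w\le C\|o\|_w+C_*.$$

Under (d), the sequence $o$ is Carleson, so $\|\gamma\|_w\le C_*$.

Under (a), we use Lemmas 8, 9 and 10, together with $\gamma_k\le\eta$ on $E_k$. They give
$$\|o\|_w\le C\|u\|_w+C\eta\|\gamma\|_w+C_*\le C(\lambda^{-1/2}+\eta)\|\gamma\|_w+C_*.$$
Choose $\lambda$ large and then $\eta$ small. Again we get $\|\gamma\|_w\le C_*$.

In both cases, use $w_k\ge e^{-M}$ on $E_k$, restore the terms with $\gamma_k>\eta$ by (5.1), and let $N\to\infty$. This gives
$$\int_E\sum_{k\ge0}\gamma_k^2\,d\mu\le C_*.$$
Undoing the normalization, every ball $B(p,r_j)$ contains a subset of at least a quarter of its $\mu$-measure on which $\sum_{k\ge j}\gamma_k^2\le C_*$.

We finish with the John–Nirenberg–Strömberg argument. Take Christ's dyadic cubes on $\Gamma$ [Ch]. On a cube $Q$ of generation $k$, we have $\gamma_k\approx\gamma_Q:=\inf_Q\gamma_k$. Each cube $Q$ contains a surface ball of comparable size. Hence
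$$\sum_{Q':\ p\in Q'\subset Q}\gamma_{Q'}^2\le C_*$$
for a fixed proportion $c>0$ of the points $p\in Q$.

Stop at the maximal subcubes of $Q$ at which the running sum exceeds $C_*$. They cover at most the proportion $1-c$ of $Q$. The cubes not contained in a stopping cube contribute at most $C_*\mu(Q)$ to $\sum_{Q'\subset Q}\gamma_{Q'}^2\mu(Q')$. Iterating inside the stopping cubes bounds the whole sum by $C_*\mu(Q)/c$.

Thus $\gamma$ is Carleson. Finally, $\beta_k(p)\lesssim\beta_{k-1}(q)$ for $q\in B(p,r_k)$, so $\beta_k\lesssim\gamma_k$. This proves (c) and completes the proof of Theorem 1. ∎
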